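\documentclass[12pt]{article}

\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\flap}{(-\Delta)^s}
\DeclareMathOperator{\dv}{div}

\title{Boundary comparison and uniqueness for the fractional Brezis--Nirenberg problem in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we classify the positive solutions of the fractional Brezis--Nirenberg problem in the unit ball $B\subset\R^n$,
\begin{equation*}
\begin{cases}
\flap u=\lambda u+u^p, &\text{in } B,\\
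u=0, &\text{in } B^c,
\end{cases}
\end{equation*}
where $0<s<1$ and $\lambda>0$. For $s=1$, uniqueness can be derived from Sturm's comparison of a solution with a solution of the linearized equation. This comparison is false for the fractional Laplacian. We first prove an averaged form of it, which still controls the boundary derivatives. We then show that in every dimension, and for every $p>1$ up to and including the critical exponent $\frac{n+2s}{n-2s}$, there is at most one positive solution, and that it is nondegenerate. At the critical exponent we obtain the exact range of solvability and of a priori estimates. Uniqueness fails immediately above the critical exponent.
\end{abstract}

\section{Introduction}

In this paper, we are concerned with the Dirichlet problem
\begin{equation}\label{main}
\begin{cases}
\flap u=\lambda u+u^p,\quad u>0, &\text{in } B,\\
u=0, &\text{in } B^c,
\end{cases}
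\end{equation}
where $B=B_1(0)\subset\R^n$, $n\ge1$, $0<s<1$, $p>1$ and $\lambda>0$. We first establish a comparison theorem for the boundary behavior of radial solutions of linear equations. We then use it to prove that \eqref{main} has at most one solution whenever
\begin{equation}\label{range}
(n-2s)\,p\le n+2s .
\end{equation}
The main case is that of equality, the \emph{fractional Brezis--Nirenberg problem}.

The fractional Laplacian and its bilinear form are
\begin{align*}
\flap u(x)&=C_{n,s}\,P.V.\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy,\\
\cE(u,v)&=\frac{C_{n,s}}2\iint\frac{(u(x)-u(y))(v(x)-v(y))}{|x-y|^{n+2s}}\,dx\,dy .
\end{align*}
We write $\cE(u)=\cE(u,u)$ and $\cH=\{v\in H^s(\R^n): v=0\text{ in }B^c\}$, and we denote by $\lambda_1$ the first Dirichlet eigenvalue of $\flap$ in $B$. Solutions of \eqref{main} are classical, that is, they belong to $C(\R^n)\cap C^{1,1}_{loc}(B)$. Under \eqref{range}, nontrivial nonnegative weak solutions in $\cH$ are bounded, by \cite[Proposition 2.2]{BCSS} if $n>2s$ and by the Sobolev embedding otherwise. They are therefore positive and classical. For a radial function $v=v(r)$ we denote the fractional boundary derivative by
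\[
\psi(v):=\lim_{r\to1^-}\frac{v(r)}{(1-r^2)^s}.
\]

For subcritical nonlinearities, blow-up analysis and Liouville theorems give a priori estimates for positive solutions. Guo, Li and Ouyang \cite{GLO} recently carried this out on unbounded domains by means of a local $C^s$ boundary estimate. At the critical exponent the limit equation has positive solutions and this method stops. The set of solutions then depends on the lower order term, as Brezis and Nirenberg \cite{BN} discovered for $s=1$. In the fractional critical problem, there is no solution for $\lambda\le0$ by the Pohozaev identity of Ros-Oton and Serra \cite{RSpoh}, and there is one for each $\lambda\in(0,\lambda_1)$ when $n\ge4s$ by Servadei and Valdinoci \cite{SV}. Minimizers in the dimensions $2s<n<4s$ were studied by De Nitti and K\"onig \cite{DK}.

For $s=1$, uniqueness for \eqref{main} up to the critical exponent was proved with ODE methods by Kwong and Li \cite{KL}, Zhang \cite{Z}, Srikanth \cite{Sr}, and Adimurthi and Yadava \cite{AY}. For $0<s<1$, Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} proved uniqueness of ground states, that is, of solutions of Morse index one, in $\R^n$ with $\lambda<0$. Jiang, Zeng and Zhou \cite{JZZ} removed the index assumption for $n=1$. In the ball, uniqueness of ground states for subcritical $p$ is due to DelaTorre and Parini \cite{DP} for $\lambda=0$ and to Fall and Weth \cite{FW2} for $\lambda\le0$. Uniqueness among all positive solutions was obtained for some one-dimensional problems with $\lambda\le0$ in \cite{FW1}, for subcritical problems with $s$ or $p$ close to $1$ in \cite{DIS}, and for $\lambda=0$ and slightly subcritical $p$ in \cite{DMIS}.

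Is the solution of the fractional Brezis--Nirenberg problem in a ball unique? To our knowledge this has been open even for minimizers, and also for subcritical $p$ outside perturbative regimes.

The difficulty lies in the sign of $\lambda$. Let $w$ be a radial solution of the linearized equation with one sign change. When $\lambda<0$, the two sides of the linearized Pohozaev identity have opposite signs, which excludes $w$. When $\lambda>0$ they have the same sign, and one has to compare their sizes. For $s=1$ this is possible because the sign of the Wronskian makes $w/u$ monotone. For $0<s<1$ this quotient is \emph{never} monotone (Remark \ref{notmono}). Our first result says that monotonicity survives in an averaged form.

\begin{theorem}\label{T1}
Let $q\in L^\infty(B)\cap C^\infty(B)$ be radial, and let $u\in\cH$ be a positive solution of $\flap u=qu$ in $B$. Let $w\in\cH$ be radial, with $\flap w\in L^\infty(B)$ and
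\begin{equation}\label{wronsk}
\int_{B_r}\big(u\,\flap w-w\,\flap u\big)\,dx\ge0,\qquad 0<r<1.
\end{equation}
Then
\begin{equation}\label{comp}
\frac{\int_{B_r}w\,dx}{\int_{B_r}u\,dx}\ \ge\ \frac{\int_{B}w\,dx}{\int_{B}u\,dx}\ \ge\ \frac{\psi(w)}{\psi(u)},\qquad 0<r<1.
\end{equation}
\end{theorem}

The proof is by duality. We show that if $\flap\chi-q\chi$ is radially decreasing, then $\chi/u$ is nonincreasing. Near a given radius, we add a multiple of $t^{2s}$ to the Caffarelli--Silvestre extension, so that it becomes a supersolution on one side of that radius and a subsolution on the other. An increase of $\chi/u$ would then force two nodal domains to cross. The use of planar topology for radial extensions goes back to \cite{FL,FLS}.

Our main result is the following application.

\begin{theorem}\label{T2}
Let $n\ge1$, $0<s<1$, $\lambda>0$, and let $p>1$ satisfy \eqref{range}. Then \eqref{main} has at most one solution. If $u$ is a solution, the operator $L_u=\flap-\lambda-pu^{p-1}$ on $\cH$ has trivial kernel and exactly one negative eigenvalue, counted with multiplicity.
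\end{theorem}

No assumption is made on the energy or the Morse index of $u$. For subcritical $p$, it follows that \eqref{main} has exactly one solution for each $\lambda\in(0,\lambda_1)$, and that this solution attains
\[
S_\lambda:=\inf_{v\in\cH\setminus\{0\}}\frac{\cE(v)-\lambda\norm{v}_{2}^2}{\norm{v}_{p+1}^2}.
\]
In the critical case, let $S=S_0$ be the Sobolev constant and put $\lambda_*:=\inf\{\lambda>0:S_\lambda<S\}$.

\begin{theorem}\label{T3}
Let $n>2s$ and $p=\frac{n+2s}{n-2s}$. Then \eqref{main} has exactly one solution $u_\lambda$ if $\lambda_*<\lambda<\lambda_1$, and none otherwise. Here $\lambda_*=0$ if $n\ge4s$, and $0<\lambda_*<\lambda_1$ if $n<4s$. The function $u_\lambda$ attains $S_\lambda$, the map $\lambda\mapsto u_\lambda\in C(\overline B)$ is $C^1$, and $\lambda^{-1}\norm{u_\lambda}_\infty^{p-1}$ is strictly decreasing. In particular, for each $\lambda_0>\lambda_*$ the a priori estimate
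\[
u(x)\le C(n,s,\lambda_0),\qquad x\in B,
\]
holds for all solutions with $\lambda\ge\lambda_0$. On the other hand, $\norm{u_\lambda}_\infty\to\infty$ as $\lambda\downarrow\lambda_*$.
\end{theorem}

Theorem \ref{T1} shows that the second radial eigenvalue of $L_u$ cannot vanish. To reach all solutions from this, we need to know that they form a connected set. This holds for every $p$, and it also shows that the critical exponent is the threshold in Theorem \ref{T2}.

\begin{theorem}\label{T4}
Let $n\ge1$, $0<s<1$ and $p>1$.
\begin{itemize}
\item[(i)] For each $\alpha>0$ there is exactly one solution $(\lambda,u)=(\lambda(\alpha),u^\alpha)$ of \eqref{main} with $u(0)^{p-1}=\alpha\lambda$. It is a $C^1$ function of $\alpha$ with values in $\R\times C(\overline B)$, and it tends to $(\lambda_1,0)$ as $\alpha\to0$.
\item[(ii)] Suppose that $n>2s$, $p>\frac{n+2s}{n-2s}$ and
\begin{equation}\label{JL}
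p\,\frac{\Gamma(\frac n2-\frac s{p-1})\,\Gamma(s+\frac s{p-1})}{\Gamma(\frac s{p-1})\,\Gamma(\frac{n-2s}2-\frac s{p-1})}>\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.
\end{equation}
Then $\lambda'(\alpha)$ changes sign infinitely many times. In particular, \eqref{main} has more than one solution for some $\lambda$.
\end{itemize}
\end{theorem}

\begin{remark}
At $p=\frac{n+2s}{n-2s}$ the left side of \eqref{JL} is $p$ times the right side. Hence \eqref{JL} holds for all slightly supercritical $p$. For the analogue of (ii) when $s=1$, see \cite{BuN,GW}.
\end{remark}

Section 2 contains the proof of Theorem \ref{T1}, and Section 3 that of Theorem \ref{T4}(i). In Section 4 we prove Theorems \ref{T2}, \ref{T3} and \ref{T4}(ii). Two lemmas on the Green function of the ball are proved in the Appendix.

\section{Boundary Comparison for Radial Solutions}

We begin with the linear facts that we need. Let $G$ be the Green operator of $\flap$ in $B$, and let
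\[
M(x):=(1-|x|^2)^{s-1}\ \text{ in }B,\qquad M:=0\ \text{ in }B^c.
\]
For $h\in L^\infty(B)$, the function $Gh\in\cH$ solves $\flap v=h$ in $B$, and $\norm{Gh}_{C^s(\R^n)}\le C\norm{h}_\infty$ by \cite[Proposition 1.1]{RSreg}. In particular, $G$ is compact on $C(\overline B)$. Solutions in $\cH$ of linear equations with bounded potential and right side are bounded. Solutions are smooth in $B$ when the potential and the right side are. The next lemma is proved in the Appendix.

\begin{lemma}\label{green}
There are positive constants $\kappa$ and $C$, depending on $n$ and $s$, such that $G1=C(1-|x|^2)^s$ in $B$ and
\begin{equation}\label{psi}
\psi(Gh)=\kappa\int_BMh\,dx\qquad\text{for every radial }h\in L^\infty(B).
\end{equation}
Moreover, $GM/M\to0$ as $|x|\to1$.
\end{lemma}

The extension of a function $v$ to $\R^{n+1}_+$ is
\[
Ev(x,t)=c_{n,s}\int_{\R^n}\frac{t^{2s}\,v(y)}{(|x-y|^2+t^2)^{\frac{n+2s}2}}\,dy,
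\]
normalized by $E1=1$.

\begin{proposition}[\cite{CS,CaSi}]\label{ext}
The extension solves $\dv(t^{1-2s}\nabla Ev)=0$. There is $d_s>0$ such that $-d_s\,t^{1-2s}\partial_tEv\to\flap v$ as $t\to0$ wherever $v$ is smooth. If $v\in H^s(\R^n)$, and $\Phi\in H^1(\R^{n+1}_+,t^{1-2s})$ has bounded support and trace $\phi$, then
\[
d_s\int t^{1-2s}\nabla Ev\cdot\nabla\Phi=\cE(v,\phi),\qquad \cE(\phi)\le d_s\int t^{1-2s}|\nabla\Phi|^2 .
\]
\end{proposition}

Let $q$ and $u$ be as in Theorem \ref{T1}. Since $u$ is positive, it is the first eigenfunction of $\flap-q$. Hence it is radial, and
\begin{equation}\label{ground}
\cE(\phi)-\int_Bq\phi^2>0\qquad\text{for every }\phi\in\cH\setminus\R u.
\end{equation}
The Hopf lemma \cite[Proposition 3.3]{FJ} gives $u\ge c(1-|x|^2)^s$ in $B$, so $\psi(u)>0$. The following lemma is the main step.

\begin{lemma}\label{ratio}
Let $N\in C^\infty(\overline B)$ be radial and strictly decreasing. Let $\chi\in\cH$ be a radial solution of $\flap\chi-q\chi=N$ in $B$. Then $\chi/u$ is nonincreasing in $r$.
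\end{lemma}

\begin{proof}
The function $\chi$ is continuous in $\R^n$ and smooth in $B$. Suppose that $(\chi/u)'(r_0)>0$ for some $r_0\in(0,1)$. Moving $r_0$ slightly, we may assume that $\sigma:=N(r_0)\ne0$. Put
\[
\eta:=\chi-\frac{\chi(r_0)}{u(r_0)}\,u.
\]
There are $0<r_1<r_0<r_2<1$ such that
\begin{equation}\label{cross}
\eta<0\ \text{ on }[r_1,r_0),\qquad \eta>0\ \text{ on }(r_0,r_2].
\end{equation}
Define
\[
Y:=E\eta+\frac{\sigma}{2s\,d_s}\,t^{2s}.
\]
This function is continuous on $\overline{\R^{n+1}_+}$, has locally finite weighted energy, and has trace $\eta$. If $\Phi$ is as in Proposition \ref{ext} and its trace $\phi$ vanishes outside $B$, then
\begin{equation}\label{weakY}
d_s\int t^{1-2s}\nabla Y\cdot\nabla\Phi=\cE(\eta,\phi)+\sigma\int\partial_t\Phi=\int_B(q\eta+N-\sigma)\,\phi\,dx .
\end{equation}

Regard $Y$ as a function on the closed quadrant $\{r\ge0,\ t\ge0\}$. Let $D_-$ be the component of $\{Y<0\}$ containing $(r_1,0)$, and $D_+$ the component of $\{Y>0\}$ containing $(r_2,0)$. Both are relatively open and path connected. For large $r+t$ we have $|E\eta|\le Ct^{2s}(r+t)^{-n-2s}$, and hence $\sigma Y\ge0$. Therefore \emph{at least one of $D_-$, $D_+$ is bounded}.

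Suppose that $D\in\{D_-,D_+\}$ is bounded, and let $\Phi=Y\mathbf 1_D$. For $\varepsilon>0$ the function $(|Y|-\varepsilon)_+\mathbf 1_D$ has compact support in $D$. Letting $\varepsilon\to0$, we see that $\Phi$ is admissible in \eqref{weakY}, with $\nabla\Phi=\mathbf 1_D\nabla Y$. Its trace $\phi$ is continuous and vanishes at exactly one of $r_1,r_2$, so $\phi\notin\R u$. By \eqref{ground}, Proposition \ref{ext} and \eqref{weakY},
\[
0<\cE(\phi)-\int_Bq\phi^2\le d_s\int t^{1-2s}|\nabla\Phi|^2-\int_Bq\phi^2=\int_B(N-\sigma)\,\phi\,dx .
\]
Now $N-\sigma$ is positive for $r<r_0$ and negative for $r>r_0$. In view of \eqref{cross}, we conclude:
\begin{itemize}
\item if $D_-$ is bounded, it contains a point $P_-=(r_3,0)$ with $r_2<r_3<1$;
\item if $D_+$ is bounded, it contains a point $P_+=(r_4,0)$ with $0\le r_4<r_1$.
\end{itemize}

Choose $R>1$ so large that each bounded set among $D_\pm$ lies in $\{r^2+t^2<R^2\}$, and let $K$ be the closed quarter disc of radius $R$. If one of $D_\pm$ is unbounded, it contains a path in $K$ from its base point to the circular part of $\partial K$. In that case let $P_\pm$ be the endpoint of this path.

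In all cases $P_+$, $(r_1,0)$, $(r_2,0)$, $P_-$ are four distinct points of $\partial K$, in this cyclic order. A path in $K\cap D_+$ joins the first to the third, and a path in $K\cap D_-$ joins the second to the fourth. Since $K$ is a topological disc, these paths intersect. This contradicts $D_+\cap D_-=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $F=\flap w-qw$, and let $m(r)=\int_{B_r}uF$ be the left side of \eqref{wronsk}. Then $m\ge0$, and $m(0)=m(1)=0$ by the symmetry of $\cE$.

Let $N_0\in C^\infty(\overline B)$ be radial and strictly decreasing, and put $N=N_0-\int_BN_0u\big/\int_Bu$. Then $\int_BNu=0$. By the Fredholm alternative, $\flap\chi-q\chi=N$ has a radial solution $\chi\in\cH$. The quotient $\xi=\chi/u$ is bounded by Lemma \ref{green} and nonincreasing by Lemma \ref{ratio}. Hence
\[
\int_BNw=\int_BF\chi=\int_0^1m'\xi\,dr=-\int_0^1m\,\xi'\,dr\ge0 .
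\]
With $c=\int_Bw\big/\int_Bu$, this reads $\int_BN_0(w-cu)\ge0$. Taking $N_0=(1+e^{j(|x|^2-r^2)})^{-1}$ and letting $j\to\infty$, we obtain
\[
\int_{B_r}(w-cu)\ge0,\qquad\text{and therefore}\qquad \int_{B\setminus B_r}(w-cu)\le0 .
\]
The first inequality is the first half of \eqref{comp}. Dividing the second by $\int_{B\setminus B_r}(1-|x|^2)^s$ and letting $r\to1$ gives $\psi(w)\le c\,\psi(u)$.
\end{proof}

\begin{remark}\label{notmono}
Suppose that $\flap w\to0$ at $\partial B$, as is the case for solutions of the linearized equation. Then $w/u$ is not monotone unless it is constant. Otherwise one of the functions $\zeta=\pm\big(w-\frac{\psi(w)}{\psi(u)}u\big)$ is nonnegative and nontrivial, with $\psi(\zeta)=0$. Take a compact set $K\subset B$ with $\int_K\zeta>0$. Near $\partial B$,
\[
\flap(\zeta\mathbf 1_{K^c})(x)=\flap\zeta(x)+C_{n,s}\int_K\frac{\zeta(y)}{|x-y|^{n+2s}}\,dy\ge c>0 .
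\]
Comparison with the torsion function of a small interior tangent ball gives $\psi(\zeta)>0$, a contradiction.
\end{remark}

\section{The Curve of Positive Solutions}

In this section, $p>1$ is arbitrary. We first record how the derivatives of a solution behave at the boundary. The proof is in the Appendix.

\begin{lemma}\label{deriv}
Let $f(\tau)=\lambda\tau+\mu\tau^p$ with $\lambda,\mu\ge0$. Let $u$ be a positive solution of $\flap u=f(u)$ in $B$, $u=0$ in $B^c$. Put $V=f'(u)$ and $z=x\cdot\nabla u$. Then $u$ is radial, strictly decreasing and smooth in $B$, with $\psi(u)>0$ and $|\nabla u|\le CM$. Moreover,
\begin{align}
z&=G\big(Vz+2sf(u)\big)-2s\,\psi(u)\,M,\label{zeq}\\
\partial_1u&=G(V\partial_1u)-2s\,\psi(u)\,x_1M.\label{d1eq}
\end{align}
The function $z$ is unbounded and satisfies $\flap z=Vz+2sf(u)$ in $B$.
\end{lemma}

Frank, Lenzmann and Silvestre \cite[Theorem 1]{FLS} proved that a bounded, decaying radial solution of a linear equation in $\R^n$ with monotone potential is determined by its value at the origin. Their proof uses the Hamiltonian of Cabr\'e and Sire \cite{CaSi}. Chan et al.\ \cite{CGHMV} combined this idea with scaling to prove uniqueness for the fractional plasma equation. We need a statement of this kind in the ball, for solutions that blow up at the boundary as $z$ does. For this we divide by the extension of $M$ and write the Hamiltonian in toroidal coordinates.

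\begin{proposition}\label{center}
Let $V\in C^\infty(B)$ be radial, nonnegative and nonincreasing. Let $\zeta$ be radial and smooth in $B$, with $|\zeta|\le CM$ in $\R^n$ and $\flap\zeta=V\zeta$ in $B$. If $\zeta(0)=0$, then $\zeta\equiv0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Change of variables.} Let $Z=E\zeta$, regarded as a function of $(r,t)$. It solves $\dv(g\nabla Z)=0$ with $g=r^{n-1}t^{1-2s}$. The conformal map
\[
r+it=\tanh\frac{\rho+i\theta}2=\frac{\sinh\rho+i\sin\theta}{D},\qquad D=\cosh\rho+\cos\theta,
\]
sends $(0,\infty)\times(0,\pi)$ onto the open quadrant, with conformal factor $1/D$. The side $\theta=0$ corresponds to $B$, and there $1-r^2=2/D=\cosh^{-2}(\rho/2)$. Put $j=\frac{n-1}2$ and $l=\frac12-s$. The equation for $Z$ is equivalent to
\[
(\partial_r^2+\partial_t^2)(\sqrt g\,Z)=\Big(\frac{j(j-1)}{r^2}+\frac{l(l-1)}{t^2}\Big)\sqrt g\,Z,
\]
and hence to
\begin{equation}\label{schr}
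(\partial_\rho^2+\partial_\theta^2)(\sqrt g\,Z)=\Big(\frac{j(j-1)}{\sinh^2\rho}+\frac{l(l-1)}{\sin^2\theta}\Big)\sqrt g\,Z .
\end{equation}
Define
\[
m(\rho)=\sinh^{2j}\frac\rho2\,\cosh^{2-2j}\frac\rho2,\qquad a(\theta)=\sin^{2l}\frac\theta2\,\cos^{2-2l}\frac\theta2 .
\]
Differentiating twice, we find
\[
\frac{(\sqrt m)''}{\sqrt m}=\frac{j(j-1)}{\sinh^2\rho}+\frac14,\qquad \frac{(\sqrt a)''}{\sqrt a}=\frac{l(l-1)}{\sin^2\theta}-\frac14 .
\]
Thus $\sqrt{ma}$ satisfies the same equation \eqref{schr} as $\sqrt g\,Z$. Consequently
\[
\overline M:=\sqrt{\frac{ma}g}=\Big(\frac D2\Big)^{\frac{n-2s}2}\cosh^{2-n}\frac\rho2\,\cos^{2s}\frac\theta2
\]
solves $\dv(g\nabla\overline M)=0$, and the quotient $\Theta:=Z/\overline M$ solves $\dv(ma\nabla\Theta)=0$ in the variables $(\rho,\theta)$. That is,
\begin{equation}\label{strip}
a\,(\Theta_{\rho\rho}+b\,\Theta_\rho)+(a\,\Theta_\theta)_\theta=0,\qquad b:=\frac{m'}m=\frac{n-1}{\sinh\rho}+\tanh\frac\rho2>0 .
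\end{equation}

\emph{Step 2. $\Theta$ is bounded.} The function $\overline M$ is even in $\rho$, so it is a smooth positive solution of the extension equation in all of $\R^{n+1}_+$. It is continuous up to $B\times\{0\}$, where it equals $M$. The maximum principle gives $E\varphi\le\overline M$ for every $\varphi\in C_c(B)$ with $0\le\varphi\le M$. By monotone convergence $EM\le\overline M$, and so $|\Theta|\le C$.

\emph{Step 3. Behavior on the sides.} The Poisson formula becomes
\[
\Theta=c\,\sin^{2s}\frac\theta2\,\cosh^{n-2}\frac\rho2\int_B\zeta(y)\,\Xi^{-\frac{n+2s}2}\,dy,
\]
where
\[
\Xi=(1+|y|^2)\cosh\rho-(1-|y|^2)\cos\theta-2y_1\sinh\rho.
\]
Since $\Xi>0$ for $y\in\overline B$ and $0<\theta\le\pi$, the function $\Theta$ is smooth on $\R\times(0,\pi]$ and even in $\rho$. In particular, $a\Theta_\theta=0$ at $\theta=\pi$ and $\Theta_\rho=0$ at $\rho=0$.

Since $\zeta$ is smooth in $B$, the functions $Z$ and $t^{1-2s}Z_t$ and all their $x$-derivatives are continuous up to $B\times\{0\}$. This remains true after applying powers of $t\partial_t$, because $t\partial_t(t^{1-2s}Z_t)=-t^{2-2s}\Delta_xZ$. Also
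\[
\partial_\rho=\frac{1-r^2+t^2}2\,\partial_r-rt\,\partial_t,\qquad \partial_\theta=rt\,\partial_r+\frac{1-r^2+t^2}2\,\partial_t,
\]
and $\overline M$ is smooth and even in $\theta$ near $\theta=0$. Hence $\Theta$, $a\Theta_\theta$ and their $\rho$-derivatives are continuous up to $\theta=0$. Proposition \ref{ext} gives
\begin{equation}\label{robin}
-a\,\Theta_\theta\big|_{\theta=0}=W\omega,\qquad \omega(\rho):=\Theta(\rho,0)=\frac\zeta M,\qquad W(\rho):=\frac{(1-r^2)^{2s}\,V(r)}{2d_s},
\end{equation}
where $r=\tanh(\rho/2)$. Note that $W'\le0$. Since $a$ and $1/a$ are integrable near $\theta=0$, the integrals below can be differentiated in $\rho$.

\emph{Step 4. The Hamiltonian.} Set
\[
H(\rho)=\int_0^\pi a\,(\Theta_\rho^2-\Theta_\theta^2)\,d\theta+W\omega^2,\qquad I(\rho)=\int_0^\pi a\,\Theta^2\,d\theta .
\]
Using \eqref{strip}, \eqref{robin} and an integration by parts in $\theta$, we obtain
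\begin{align}
H'&=-2b\int_0^\pi a\,\Theta_\rho^2\,d\theta+W'\omega^2\le0,\label{Hp}\\
I''+bI'&=2\int_0^\pi a\,(\Theta_\rho^2+\Theta_\theta^2)\,d\theta-2W\omega^2\ge-2H.\label{Ip}
\end{align}
Since $\omega(0)=0$ and $\Theta_\rho(0,\cdot)=0$, we have $H(0)\le0$. If $H\not\equiv0$, there is $\varepsilon>0$ with $H\le-\varepsilon$ for large $\rho$. Then $(mI')'\ge2\varepsilon m$ by \eqref{Ip}. As $m\sim e^\rho/4$, it follows that $\liminf_{\rho\to\infty}I'\ge2\varepsilon$, which contradicts Step 2. Hence $H\equiv0$, and \eqref{Hp} forces $\Theta_\rho\equiv0$. Therefore $\omega\equiv\omega(0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}(i)}

Let $X$ be the space of radial functions in $C(\overline B)$. For a solution of \eqref{main}, put $\alpha=u(0)^{p-1}/\lambda$ and $v=u/u(0)$. Then
\[
\mathcal F(\alpha,\lambda,v):=\Big(v(0)-1,\ v-\lambda G(v+\alpha v_+^p)\Big)=0 .
\]
The map $\mathcal F:\R\times\R\times X\to\R\times X$ is $C^1$. Let $\Sigma$ be the set of its zeros with $\alpha\ge0$, $\lambda>0$ and $v>0$ in $B$. The points of $\Sigma$ with $\alpha>0$ correspond bijectively to the solutions of \eqref{main}, through $u=(\alpha\lambda)^{1/(p-1)}v$. The only point with $\alpha=0$ is $(0,\lambda_1,\varphi_1)$, where $\varphi_1$ is the first eigenfunction with $\varphi_1(0)=1$. We show that the projection $\pi:\Sigma\to[0,\infty)$ onto the variable $\alpha$ is a proper local homeomorphism.

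On $\Sigma$ we have $0\le v\le1$ by Lemma \ref{deriv}. Testing the equation with $\varphi_1$ gives
\begin{equation}\label{lambdabd}
\frac{\lambda_1}{1+\alpha}\le\lambda\le\lambda_1,\qquad\text{and}\quad\lambda<\lambda_1\ \text{ if }\alpha>0 .
\end{equation}
Since $G$ is compact, a sequence in $\Sigma$ with bounded $\alpha$ has a convergent subsequence. Its limit has $\lambda>0$, $v\ge0$ and $v(0)=1$, so $v>0$ in $B$. Thus $\pi$ is proper.

Fix a point of $\Sigma$, and let $f(\tau)=\lambda(\tau+\alpha\tau^p)$ and $V=f'(v)$. The derivative of $\mathcal F$ with respect to $(\lambda,v)$ is
\begin{equation}\label{DF}
(\nu,\varphi)\longmapsto\Big(\varphi(0),\ \varphi-G(V\varphi)-\frac\nu\lambda\,Gf(v)\Big).
\end{equation}
This is a compact perturbation of the identity of $\R\times X$. Let $(\nu,\varphi)$ be in its kernel, and set
\[
\zeta=\varphi-\frac\nu{2s\lambda}\,x\cdot\nabla v .
\]
By Lemma \ref{deriv}, we have $\flap\zeta=V\zeta$ in $B$, $|\zeta|\le CM$ and $\zeta(0)=0$, and $V$ is positive and nonincreasing. Proposition \ref{center} gives $\zeta\equiv0$. Since $\varphi$ is bounded and $x\cdot\nabla v$ is not, $\nu=0$ and $\varphi=0$. So \eqref{DF} is an isomorphism.

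By the implicit function theorem, the nearby zeros $(\tilde\alpha,\tilde\lambda,\tilde v)$ of $\mathcal F$ form a $C^1$ graph over $\tilde\alpha$. Lemma \ref{green} gives $v\ge c(1-r^2)^s$ and $|\tilde v-v|\le o(1)(1-r^2)^s$ as $\tilde\alpha\to\alpha$, so $\tilde v>0$ in $B$. Thus $\pi$ is a local homeomorphism.

It follows that the number of points in $\pi^{-1}(\alpha)$ is finite and locally constant. It equals one at $\alpha=0$. Hence
\[
\Sigma=\{(\alpha,\lambda(\alpha),v^\alpha):\alpha\ge0\}
\]
is a single $C^1$ graph, which proves Theorem \ref{T4}(i). \qed

\section{Uniqueness and A Priori Estimates of Solutions}

Let $u$ be a solution of \eqref{main}. Throughout this section we write
\[
f(u)=\lambda u+u^p,\qquad V=\lambda+pu^{p-1},\qquad Q(\varphi)=\cE(\varphi)-\int_BV\varphi^2 .
\]
We first treat the nonradial directions. For subcritical $p$ the next lemma is contained in \cite[Theorem 1.1]{FW1}. We include a short proof for all $p$.

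\begin{lemma}\label{nonrad}
Every eigenfunction of $L_u$ with a nonpositive eigenvalue is radial.
\end{lemma}

\begin{proof}
A nonradial eigenfunction has a nonzero odd part with respect to some hyperplane through the origin, and this part is again an eigenfunction. So it suffices to show that the minimum $\Lambda$ of $\cE(\varphi)/\int_BV\varphi^2$ over functions that are odd in $x_1$ is greater than $1$.

Let $B^+=B\cap\{x_1>0\}$, and let $G^-$ be the operator on $B^+$ with kernel $G(x,y)-G(x,\bar y)$, where $\bar y$ is the reflection of $y$. This kernel is symmetric and positive by \eqref{boggio} below. A minimizer $\varphi$ is bounded and satisfies $|\varphi|\le\Lambda G^-(V|\varphi|)$ in $B^+$. By \eqref{d1eq}, the function $e=-\partial_1u\ge0$ satisfies $e>G^-(Ve)$ in $B^+$. Therefore
\[
\int_{B^+}V|\varphi|\,e\le\Lambda\int_{B^+}V|\varphi|\,G^-(Ve)<\Lambda\int_{B^+}V|\varphi|\,e ,
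\]
and $\Lambda>1$.
\end{proof}

Next we need the Pohozaev identity of \cite{RSpoh} and its linearization.

\begin{lemma}\label{poh}
Let $\delta=1-\frac{n(p-1)}{2s(p+1)}$. Then
\begin{equation}\label{P1}
\psi(u)^2=\kappa\Big(\lambda\int_Bu^2+\delta\int_Bu^{p+1}\Big),
\end{equation}
and this also holds for $\lambda=0$. If $w\in\cH$ is radial and $L_uw=0$, then
\begin{equation}\label{P2}
\int_Bu^pw=0,\qquad \psi(u)\,\psi(w)=\kappa\lambda\int_Buw .
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{zeq} by $f(u)$ and integrate. Using $Gf(u)=u$ and \eqref{psi}, we get
\[
\frac{2s}\kappa\,\psi(u)^2=\int_B\big(uV-f(u)\big)z+2s\int_Buf(u).
\]
Since $uV-f(u)=(p-1)u^p$ and $\int_Bu^pz=-\frac n{p+1}\int_Bu^{p+1}$, this is \eqref{P1}. The first identity in \eqref{P2} follows from $L_uu=-(p-1)u^p$. Finally, multiply \eqref{zeq} by $Vw$ and integrate. Using $G(Vw)=w$ and \eqref{psi}, we get $\psi(u)\psi(w)=\kappa\int_Bf(u)w=\kappa\lambda\int_Buw$.
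\end{proof}

Note that \eqref{range} is equivalent to $\delta\ge0$.

\subsection{Proof of Theorem \ref{T2}}

We use the following oscillation theorem of Fall and Weth.

\begin{proposition}[{\cite[Theorem 1.1]{FW2}}]\label{osc}
Let $V\in L^\infty(B)$ be radial, nonincreasing and locally H\"older continuous. Then the second radial eigenvalue of $\flap-V$ on $\cH$ has an eigenfunction $w$ with $w>0$ in $B_{r_0}$ and $w<0$ in $B\setminus\overline{B_{r_0}}$, for some $r_0\in(0,1)$.
\end{proposition}

\emph{Step 1. The second radial eigenvalue of $L_u$ is not zero.} Suppose that it is zero, and let $w$ be given by Proposition \ref{osc}. Put
\[
\gamma=-\frac{\psi(w)}{\psi(u)}\ge0,\qquad \zeta=w+\gamma u .
\]
By \eqref{P2} and \eqref{P1},
\begin{equation}\label{neg}
\kappa\lambda\int_Bu\zeta=-\gamma\,\psi(u)^2+\gamma\kappa\lambda\int_Bu^2=-\gamma\kappa\delta\int_Bu^{p+1}\le0 .
\end{equation}
On the other hand,
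\[
\int_{B_r}\big(u\,\flap w-w\,\flap u\big)=(p-1)\int_{B_r}u^pw .
\]
This function of $r$ increases on $(0,r_0)$, decreases on $(r_0,1)$, and vanishes at $r=0$ and $r=1$. It is therefore nonnegative. Theorem \ref{T1}, with $q=\lambda+u^{p-1}$, gives
\[
k(r):=\int_{B_r}\zeta\ge0,\qquad 0<r<1 .
\]
Since $w$ changes sign, $\zeta\not\equiv0$ and so $k\not\equiv0$. As $u$ is strictly decreasing and $u(1)=0$,
\[
\int_Bu\zeta=\int_0^1\big(-u'(r)\big)\,k(r)\,dr>0 .
\]
This contradicts \eqref{neg}.

\emph{Step 2. Morse index and nondegeneracy.} For $\alpha\ge0$, let $\sigma_1(\alpha)\le\sigma_2(\alpha)\le\cdots$ be the radial eigenvalues of
\[
\flap-\lambda(\alpha)\big(1+p\alpha(v^\alpha)^{p-1}\big).
\]
For $\alpha>0$ this operator is $L_{u^\alpha}$. By the min-max principle, each $\sigma_k$ is continuous on $[0,\infty)$. At $\alpha=0$ the operator is $\flap-\lambda_1$, so $\sigma_2(0)>0$. By Step 1, $\sigma_2(\alpha)>0$ for all $\alpha$. Also $\sigma_1(\alpha)<0$ for $\alpha>0$, because $Q(u)=-(p-1)\int_Bu^{p+1}<0$. By Lemma \ref{nonrad}, $L_{u^\alpha}$ has trivial kernel and exactly one negative eigenvalue. By Theorem \ref{T4}(i), this covers all solutions of \eqref{main}.

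\emph{Step 3. Uniqueness.} Let $\dot u=\partial_\alpha u^\alpha$. Differentiating $u=G(\lambda u+u^p)$ and $u(0)^{p-1}=\alpha\lambda$ along the curve, we obtain
\begin{equation}\label{udot}
L_u\dot u=\lambda'(\alpha)\,u,\qquad (p-1)\,u(0)^{p-2}\,\dot u(0)=\lambda+\alpha\lambda'(\alpha).
\end{equation}
If $\lambda'(\alpha)=0$ for some $\alpha>0$, then $\dot u$ is a nonzero element of the kernel of $L_u$, contrary to Step 2. Together with \eqref{lambdabd}, this shows that
\begin{equation}\label{mono}
\lambda'(\alpha)<0\qquad\text{for all }\alpha>0 .
\end{equation}
Hence each value of $\lambda$ is taken at most once, and Theorem \ref{T2} is proved. \qed

\subsection{Proof of Theorem \ref{T3}}

\emph{Step 1. Existence.} Since $S_\lambda\to0$ as $\lambda\uparrow\lambda_1$, we have $\lambda_*<\lambda_1$. For $\lambda_*<\lambda<\lambda_1$ we have $0<S_\lambda<S$, and we argue as in \cite[Lemma 1.2]{BN}. Let $v_j\rightharpoonup v$ be a nonnegative minimizing sequence with $\norm{v_j}_{p+1}=1$, and let $\vartheta=\norm{v}_{p+1}^{p+1}$. The Brezis--Lieb lemma gives
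\[
S_\lambda\ge S_\lambda\,\vartheta^{\frac2{p+1}}+S\,(1-\vartheta)^{\frac2{p+1}}.
\]
This forces $\vartheta=1$. So $v$ is a minimizer, and a multiple of $v$ solves \eqref{main}. It is the only solution by Theorem \ref{T2}.

\emph{Step 2. Nonexistence.} Let $u$ solve \eqref{main}. Then $\lambda<\lambda_1$ by \eqref{lambdabd}. We show that $\lambda>\lambda_*$ by the center of mass argument of Hersch \cite{H}, in the form used by Frank and Lieb \cite{FLi}. For $\ell>0$, define $\omega:\R^n\to\mathbb S^n$ by
\[
\omega(x)=\frac{(2\ell x,\ \ell^2-|x|^2)}{\ell^2+|x|^2}.
\]
By symmetry and the intermediate value theorem, we can choose $\ell$ so that $\int_Bu^{p+1}\omega=0$. Then each $u\omega_i$ is $Q$-orthogonal to $u$. Since $Q(u)<0$ and $u$ has Morse index one by Theorem \ref{T2}, we have $Q(u\omega_i)\ge0$. Using $|\omega|=1$, we compute
\[
0\le\sum_{i=1}^{n+1}Q(u\omega_i)=Q(u)+\iint K(x,y)\,u(x)u(y)\,dx\,dy,
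\]
where
\[
K(x,y)=C_{n,s}\frac{1-\omega(x)\cdot\omega(y)}{|x-y|^{n+2s}}\ge0 .
\]
Let $U=c\,\big(\ell/(\ell^2+|x|^2)\big)^{\frac{n-2s}2}$, with $c=c(n,s)$ chosen so that $\flap U=U^p$. It is a Sobolev extremal \cite{L}, so $\norm{U}_{L^{p+1}(\R^n)}^{p-1}=S$. The functions $U\omega_i$ are multiples of the derivatives of $U$ with respect to $x_1,\dots,x_n$ and $\ell$. Hence $\flap(U\omega_i)=pU^p\omega_i$, and
\[
\int K(x,y)\,U(y)\,dy=\sum_i\omega_i\,\flap(U\omega_i)-\flap U=(p-1)\,U^p .
\]
Since $2u(x)u(y)\le u(x)^2\frac{U(y)}{U(x)}+u(y)^2\frac{U(x)}{U(y)}$ and $Q(u)=-(p-1)\int_Bu^{p+1}$, we obtain
\[
\int_Bu^{p+1}\le\int_BU^{p-1}u^2\le\norm{U}_{L^{p+1}(B)}^{p-1}\norm{u}_{p+1}^2<S\norm{u}_{p+1}^2 .
\]
The left side equals $\cE(u)-\lambda\norm{u}_2^2$. Hence $S_\mu<S$ for all $\mu$ close to $\lambda$, and $\lambda>\lambda_*$.

\emph{Step 3. The value of $\lambda_*$.} If $n\ge4s$, then $S_\lambda<S$ for every $\lambda>0$ by \cite{SV}, so $\lambda_*=0$. If $n<4s$, then $G(x,y)\le C|x-y|^{2s-n}$ is bounded in $L^2(B)$ uniformly in $y$. For any solution, \eqref{psi} and \eqref{P1} with $\delta=0$ then give
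\[
\norm{u}_2\le C\int_Bf(u)\le\frac C\kappa\,\psi(u)=C\sqrt{\lambda/\kappa}\,\norm{u}_2 .
\]
So $\lambda$ is bounded away from zero, and $\lambda_*>0$ by Step 1.

\emph{Step 4. A priori estimates.} By \eqref{mono} and Steps 1 and 2, $\alpha\mapsto\lambda(\alpha)$ is a decreasing $C^1$ diffeomorphism of $(0,\infty)$ onto $(\lambda_*,\lambda_1)$. Its inverse is $\alpha(\lambda)=\lambda^{-1}\norm{u_\lambda}_\infty^{p-1}$. Thus $\lambda\mapsto u_\lambda$ is $C^1$, and
\[
\norm{u_\lambda}_\infty^{p-1}\le\lambda_1\,\alpha(\lambda_0)\qquad\text{for }\lambda_*<\lambda_0\le\lambda<\lambda_1 .
\]
Suppose that $\norm{u_\lambda}_\infty$ stays bounded along a sequence $\lambda\downarrow\lambda_*$. By \eqref{lambdabd} we have $\norm{u_\lambda}_\infty^{p-1}\ge\lambda_1-\lambda$. So a subsequence converges to a positive solution with $\lambda=\lambda_*$. This contradicts Step 2 if $\lambda_*>0$, and \eqref{P1} if $\lambda_*=0$. \qed

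\subsection{Proof of Theorem \ref{T4}(ii)}

We use the Liouville theorem of D\'avila, Dupaigne and Wei.

\begin{proposition}[{\cite[Theorem 1.1]{DDW}}]\label{ddw}
Let $n>2s$, and let $p>\frac{n+2s}{n-2s}$ satisfy \eqref{JL}. Let $U\ge0$ be a bounded solution of $\flap U=U^p$ in $\R^n$, of class $C^{2s'}(\R^n)$ for some $s'\in(s,1)$. Suppose that
\[
Q_U(\varphi):=\cE(\varphi)-p\int U^{p-1}\varphi^2\ge0
\]
for all $\varphi\in C^1_c$ supported outside some fixed ball. Then $U\equiv0$.
\end{proposition}

\emph{Step 1. The Morse index of $u^\alpha$ tends to infinity as $\alpha\to\infty$.} Now $\delta<0$, and \eqref{P1} gives
\[
\lambda\int_Bu^2>|\delta|\int_Bu^{p+1}\ge|\delta|\,(\lambda_1-\lambda)\int_Bu^2 .
\]
So $\lambda(\alpha)\ge c>0$, and $R_\alpha:=(\alpha\lambda(\alpha))^{1/(2s)}\to\infty$. The functions $U_\alpha(x)=v^\alpha(x/R_\alpha)$ satisfy $0\le U_\alpha\le U_\alpha(0)=1$ and $\flap U_\alpha=U_\alpha^p+U_\alpha/\alpha$ in $B_{R_\alpha}$.

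Suppose that the index is bounded along a sequence $\alpha\to\infty$. By interior estimates, a subsequence of $U_\alpha$ converges locally uniformly to a bounded entire solution $U$ with $U(0)=1$, which has the regularity required in Proposition \ref{ddw}. The form $Q_U$ has finite index on compactly supported Lipschitz functions. Let $e_1,\dots,e_J$ be a $Q_U$-orthogonal basis of a maximal negative subspace, with $Q_U(e_i)=-1$. For $\varphi$ supported outside a large ball,
\begin{equation}\label{almost}
Q_U(\varphi)\ge-\sum_iQ_U(\varphi,e_i)^2\ge-C\,T(\varphi)^2,\qquad T(\varphi):=\int\frac{|\varphi(x)|}{|x|^{n+2s}}\,dx .
\end{equation}
By Proposition \ref{ddw} and the inequality $Q_U(|\varphi|)\le Q_U(\varphi)$, for every $R$ there are nonnegative $\phi_1,\phi_2$ with $Q_U(\phi_i)<0$ and $T(\phi_i)=1$, supported in $\{R<|x|<R'\}$ and $\{|x|>R'\}$ respectively, for some $R'$. Then
\[
Q_U(\phi_1+\phi_2)\le-2C_{n,s}\iint\frac{\phi_1(x)\phi_2(y)}{(2|y|)^{n+2s}}\,dx\,dy=-c\int\phi_1\le-cR^{n+2s}.
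\]
For large $R$ this contradicts \eqref{almost}.

\emph{Step 2. Turning points.} Let $k\ge2$. We have $\sigma_k(0)>0$, while $\sigma_k(\alpha)<0$ for large $\alpha$ by Step 1 and Lemma \ref{nonrad}. Put
\[
b_k=\inf\{\alpha:\sigma_k(\alpha)<0\},\qquad a_k=\sup\{\alpha<b_k:\sigma_k(\alpha)>0\}.
\]
Then $\sigma_k=0$ on $[a_k,b_k]$, and $\sigma_k$ takes both signs in every neighborhood of this interval. Also $a_k\to\infty$, since the potential is bounded for bounded $\alpha$.

On $[a_k,b_k]$ the eigenvalue $\sigma_k$ is simple by Proposition \ref{center}. So near this interval it has a normalized eigenfunction $w$ that depends continuously on $\alpha$. By \eqref{udot},
\begin{equation}\label{turn}
\sigma_k(\alpha)\int_B\dot u\,w=\lambda'(\alpha)\int_Buw .
\end{equation}
Let $\alpha\in[a_k,b_k]$. If $\int_Buw=0$, then $\int_Bf(u)w=0$ by \eqref{P2}. The second component of \eqref{DF} would then be orthogonal to $Vw$ for all $(\nu,\varphi)$, although \eqref{DF} is onto. So $\int_Buw\ne0$, and $\lambda'(\alpha)=0$ by \eqref{turn}. By \eqref{udot}, $\dot u$ is then a nonzero multiple of $w$.

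Thus neither integral in \eqref{turn} vanishes near $[a_k,b_k]$, and $\lambda'$ takes both signs in every neighborhood of this interval. This completes the proof. \qed

\section{Appendix}

The Green function of the ball is given, for all $n\ge1$ and $0<s<1$, by (see \cite{BGR,Bu})
\begin{equation}\label{boggio}
G(x,y)=s\kappa\int_0^{(1-|x|^2)(1-|y|^2)}\frac{\tau^{s-1}}{(\tau+|x-y|^2)^{n/2}}\,d\tau,\qquad s\kappa=\frac{\Gamma(n/2)}{4^s\pi^{n/2}\Gamma(s)^2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{green}]
Substitute $\tau=(R^2-|x|^2)(R^2-|y|^2)/R^2$. With $\varepsilon=|x||y|/R^2$ and $\beta$ the angle between $x$ and $y$, we find that $G(x,y)$ equals
\[
2s\kappa\int_{\max(|x|,|y|)}^1\frac{(R^2-|x|^2)^{s-1}(R^2-|y|^2)^{s-1}}{R^{\,n+2s-3}}\,\frac{1-\varepsilon^2}{(1-2\varepsilon\cos\beta+\varepsilon^2)^{n/2}}\,dR .
\]
The last factor is the classical Poisson kernel, whose spherical mean is $1$. Hence, for radial $h$ with $|h|\le CM$,
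\begin{equation}\label{radG}
Gh(r)=s\kappa\int_{r^2}^1(\tau-r^2)^{s-1}g_h(\tau)\,d\tau,\qquad g_h(\tau):=\int_BM(y)\,h(\sqrt\tau\,y)\,dy .
\end{equation}
Taking $h=1$ gives the formula for $G1$. If $h$ is bounded, then $g_h$ is continuous at $\tau=1$, because dilations act continuously on $L^1$. This gives \eqref{psi}. Finally, $g_M(\tau)\le C(1-\tau)^{s-1}$, so $GM\le C(1-r^2)^{2s-1}=o(M)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{deriv}]
By the maximum principle $u=Gf(u)$, so $\psi(u)>0$ by \eqref{psi}. Radial symmetry and strict monotonicity follow from the moving plane theorem \cite[Corollary 1.2]{JW}. Smoothness follows from interior regularity, and $|\nabla u|\le CM$ is the case $\beta=1$ of \cite[Theorem 1.4(a)]{RSpoh}.

In particular, $g=g_{f(u)}$ satisfies $|g'(\tau)|\le C(1-\tau)^{s-1}$ near $\tau=1$. Integrating by parts in \eqref{radG}, we get
\[
u(r)=\psi(u)(1-r^2)^s-\kappa\int_{r^2}^1(\tau-r^2)^sg'(\tau)\,d\tau,
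\]
and therefore
\begin{equation}\label{asym}
u'(r)=-2s\,\psi(u)\,rM+O\big((1-r)^{2s-1}\big)\qquad\text{as }r\to1 .
\end{equation}

Since $u\in W^{1,1}(\R^n)$ has compact support, differentiating the equation in the sense of distributions gives $\flap z=Vz+2sf(u)$ and $\flap\partial_1u=V\partial_1u$ in $B$. Applied to $(1-|x|^2)_+^s$, whose fractional Laplacian is constant in $B$, the same operations give $\flap M=\flap(x_1M)=0$ in $B$.

Let $\zeta$ be the difference of the two sides of \eqref{zeq} or of \eqref{d1eq}. Then $\zeta$ is integrable, vanishes outside $B$, and is $s$-harmonic, hence smooth, in $B$. By \eqref{asym} and Lemma \ref{green}, $\zeta=o(M)$ at $\partial B$. For $\varepsilon>0$, the functions $\varepsilon M\pm\zeta$ are $s$-harmonic in $B$, tend to $+\infty$ at $\partial B$, and vanish outside. They cannot have a negative minimum, so they are nonnegative. Letting $\varepsilon\to0$ gives $\zeta\equiv0$. Finally, $z$ is unbounded by \eqref{asym}.
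\end{proof}

\end{document}
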